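\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\dZ{{\mathbb Z}}
\def\dR{{\mathbb R}}
\def\dT{{\mathbb T}}
\def\bP{{\mathbf P}}
\def\bE{{\mathbf E}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cX{{\mathcal X}}
\def\f{\varphi}
\def\ran{{\rm ran\,}}
\def\spn{{\rm span\,}}
\def\RE{{\rm Re\,}}
\def\Conf{{\rm Conf}}

\begin{document}

\title[Shorted operators and non-rigid projection processes]
{Kre\u{\i}n shorted operators, Toeplitz kernels, and non-rigid
determinantal projection processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G55, 47A64, 47B35, 60G10, 42C30}

\begin{abstract}
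A determinantal point process with a Hermitian kernel can be number
rigid only if the kernel is a projection. We prove that for
translation-invariant kernels the converse fails in every dimension,
both on $\dZ^d$ and on $\dR^d$. There are Borel sets $A$, dense in
measure, such that the process whose kernel is the Fourier transform
of $1_A$ has finite energy: the configuration outside a bounded window
imposes no constraint on the configuration inside. The proof
represents the conditional intensity as a Kre\u{\i}n shorted operator
of a random section of a Toeplitz kernel. It shows that rapid
oscillations of the symbol do not increase the second moment of this
quantity, to second order in their amplitude.
\end{abstract}
\maketitle

\section{Introduction}
This section fixes the notation, recalls the rigidity problem and the
shorted operators used to solve it, and lists the results.

\subsection{Notations}
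The letter $G$ stands for $\dZ^d$ or $\dR^d$, $d\ge1$, with counting or
Lebesgue measure $dx$. If $G=\dZ^d$, then $B$ is the torus
$\dT^d=\dR^d/\dZ^d$. If $G=\dR^d$, then $B$ is an arbitrary bounded
cube in $\dR^d$. Lebesgue measure on $B$ is denoted by $|\cdot|$. Put
$\cH=L^2(B)$ and $e_x(\xi)=\exp(2\pi i\,x\cdot\xi)$, $x\in G$. In both
cases
\begin{equation}\label{planch}
\int_G|(u,e_x)|^2\,dx=\|u\|^2,\qquad u\in\cH .
\end{equation}
We write $M_u$ for multiplication by $u$, and $\Delta(h_1,\dots,h_k)$
for the Gram determinant of vectors $h_i\in\cH$. The locally finite
subsets of $G$ form a Polish space $\Conf$ in the vague topology. The
cardinality of a set $Y$ is $\#Y$.

\subsection{Stationary determinantal processes}
A \textit{symbol} is a Borel function $f:B\to[0,1]$. It defines the
Toeplitz kernel
\[
K_f(x,y)=(fe_x,e_y),\qquad x,y\in G,
\]
and a translation-invariant probability measure $\bP^f$ on $\Conf$ with
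correlation functions $\det[K_f(x_i,x_j)]_{i,j=1}^n$; see
\cite{LS,ST,So}. A random set with this law is denoted by $X$, and the
expectation by $\bE^f$. The intensity of $X$ is $\int_Bf$.

The kernel $K_f$ defines an orthogonal projection in $L^2(G)$ exactly
when $f=1_A$ for a Borel set $A$. We then call $\bP^{1_A}$ a
\textit{projection process}. It describes free fermions with Fermi sea
$A$, and for an interval $A$ it is the sine process. Every projection
process is hyperuniform, that is, the variance of the number of points
in a large cube is of smaller order than the volume. Recent work on
these processes for general Borel sets $A$ includes \cite{B26}.

\subsection{Rigidity and finite energy}
Following Ghosh and Peres \cite{GP}, $X$ is called \textit{number
rigid} if for each bounded Borel set $\Lambda$ the number
$\#(X\cap\Lambda)$ is almost surely a measurable function of
$X\setminus\Lambda$.

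The opposite behaviour is the following. Let $\pi_\Lambda$ be the unit
Poisson law on $\Lambda$ if $G=\dR^d$, and the uniform law on the
subsets of $\Lambda$ if $G=\dZ^d$. We say that $X$ has \textit{finite
energy} if for each bounded Borel set $\Lambda$ the conditional law of
$X\cap\Lambda$ given $X\setminus\Lambda$ is almost surely equivalent to
$\pi_\Lambda$. Such a process is insertion and deletion tolerant in the
sense of \cite{HS}, and it is not number rigid.

Lyons and Steif \cite{LS} raised the question of tolerance for
$\bP^f$. The two basic known results are these.

\begin{theorem}\label{GKth}\cite{GK}.
If $\bP^f$ is number rigid, then $f$ is the indicator of a set.
\end{theorem}

\begin{theorem}\label{Ghth}\cite{Gh,BDQ}.
Let $d=1$ and let $A$ be a finite union of intervals. Then $\bP^{1_A}$
is number rigid.
\end{theorem}

Bufetov, Dabrowski and Qiu \cite{BDQ} prove rigidity for a wider class
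of sets, defined by the decay of the Fourier transform of $1_A$. The
Ginibre, Airy, Bessel and Gamma projection kernels also give rigid
processes \cite{GP,B16}. The Bergman projection of the disk does not
\cite{HS}, but it belongs to hyperbolic geometry. This leaves the
following problem.

\textit{Is the converse of Theorem \ref{GKth} true? In other words, is
every stationary projection process on $\dZ^d$ or $\dR^d$ number
rigid?}

To our knowledge the answer was not known in any dimension. Linear
predictors of $\#(X\cap\Lambda)$ are well understood, and for some sets
$A$ they fail, for example for a square in $\dR^2$ \cite{BDQ}; see also
\cite{GL,LR}. Their failure says nothing about nonlinear predictors.
Hyperuniform processes that are known not to be rigid, such as certain
perturbed lattices \cite{PS} and Riesz gases \cite{DV}, are treated by
methods that use their particular structure.

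\subsection{Shorted operators and Toeplitz matrices}
Let $S\ge0$ be a bounded operator in a Hilbert space and let
$\mathcal L$ be a subspace. Kre\u{\i}n's \textit{shorted operator}
$S_{\mathcal L}$ \cite{Kr} is determined by
\begin{equation}\label{short}
(S_{\mathcal L}h,h)=\inf_{u\perp\mathcal L}\,(S(h-u),h-u).
\end{equation}
Arlinski\u{\i} \cite[Theorems 6.1, 6.3, 6.5]{Arl} shorts the squared
defect operators of finite Toeplitz matrices to one coordinate. He
expresses the result through Schur parameters, reads it as a Szeg\H{o}
extremal problem, and proves that it converges to the shorted operator
of the infinite matrix. In that limit one inequality comes from the
infimum \eqref{short}. The other comes from writing an inverse
quadratic form as a supremum, which survives passage to the limit
\cite[Theorem 5.5]{Arl}.

We use the same pair of extremal formulas, with a random section of the
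Toeplitz kernel in place of an initial section. The infimum gives upper
bounds by means of trial functions. The supremum carries these bounds
to projections, where the Toeplitz kernel that we short no longer
exists.

\subsection{The aim of the paper}
We answer the problem in the negative. For $G=\dZ^d$ and for $G=\dR^d$,
in every dimension, we prove that
\begin{enumerate}
\item for each $0<\rho<|B|$ there is a Borel set $A\subset B$ with
$|A|=\rho$ such that $\bP^{1_A}$ has finite energy;
\item these sets are dense in measure among all sets of measure $\rho$;
\item the conditional intensity of a projection process can be
arbitrarily close in $L^2$ to that of an independent process;
\item for these sets the exponentials $e_x$, $x\in X$, remain complete
in $L^2(A)$ after any finite number of them is removed.
\end{enumerate}
Section \ref{back} collects background on Palm measures and a
variational principle. Section \ref{shorted} treats shorted operators
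of random sections. The main results, Theorem \ref{main} and its
corollaries, are in Section \ref{mainsec}.

\section{Palm measures and a variational principle}\label{back}

Fix $0<\rho<|B|$. For $0<\gamma<1/2$ put
\begin{gather*}
\cK=\Big\{f:\ 0\le f\le1,\ \int_Bf=\rho\Big\},\qquad
\cK_\gamma=\{f\in\cK:\ \gamma\le f\le1-\gamma\},\\
\cK_+=\bigcup_{\gamma>0}\cK_\gamma .
\end{gather*}
In the weak topology of $L^2(B)$ the set $\cK$ is compact and
metrizable. The set $\cK_+$ is norm dense in $\cK$, as one sees by
taking convex combinations with the constant $\rho/|B|$.

The \textit{reduced Palm measure} $\nu^f$ of $f\in\cK$ is the measure
of mass $\rho$ on $\Conf$ defined by
\begin{equation}\label{campbell}
\bE^f\sum_{x\in X}F\big(x,(X\setminus\{x\})-x\big)
=\int_G\int F(x,Y)\,\nu^f(dY)\,dx,\qquad F\ge0 .
\end{equation}
It is carried by the configurations that do not contain $0$. We need
the following standard facts.

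\begin{theorem}\label{facts}\cite{ST,So}.
\begin{enumerate}
\item Consider a sequence of point processes on $G$, or on finitely
many disjoint copies of $G$. Suppose that on each bounded window they
are eventually determinantal, with continuous Hermitian kernels that
converge uniformly to a kernel $K$. Then the processes converge weakly
to the determinantal process with kernel $K$.
\item The measure $\nu^f/\rho$ is determinantal with kernel
\[
K_f(x,y)-\rho^{-1}K_f(x,0)K_f(0,y).
\]
Equivalently, $\nu^f$ has correlation functions
$\det[K_f(x_i,x_j)]_{i,j=0}^n$, where $x_0=0$.
\item The measure $\bP^f$ is ergodic under translations.
\end{enumerate}
\end{theorem}

For $f\in\cK$ define
\begin{equation}\label{Phi}
\Phi(f)=\sup_g\Big\{2\int g\,d\nu^f-\int g^2\,d\bP^f\Big\}\in[0,\infty],
\end{equation}
where $g$ runs over the real bounded continuous functions on $\Conf$.

\begin{lemma}\label{lsc}
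The measures $\bP^f$ and $\nu^f$ depend continuously on $f\in\cK$, for
the weak topologies, and $\Phi$ is weakly lower semicontinuous.
Moreover, $\Phi(f)<\infty$ if and only if $\nu^f=c_f\bP^f$ with
$c_f\in L^2(\bP^f)$. In that case $\Phi(f)=\bE^fc_f^2$.
\end{lemma}

\begin{proof}
Weak convergence of symbols implies locally uniform convergence of
kernels. So the first claim follows from Theorem \ref{facts}, and
$\Phi$ is a supremum of continuous functions.

If $\Phi(f)<\infty$, then scaling $g$ in \eqref{Phi} gives
$|\int g\,d\nu^f|\le\Phi(f)^{1/2}\|g\|_{L^2(\bP^f)}$, and the Riesz
theorem provides $c_f$. If $c_f$ exists, then the expression in braces
equals $\bE^fc_f^2-\bE^f(c_f-g)^2$, and the functions $g$ are dense in
$L^2(\bP^f)$.
\end{proof}

The density $c_f$ is the \textit{conditional} (Papangelou)
\textit{intensity} at the origin. It vanishes almost surely on
$\{0\in X\}$, an event which is null when $G=\dR^d$. The next statement
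is well known.

\begin{proposition}\label{energy}
Suppose that $\nu^f=c_f\bP^f$ and that $c_f>0$ almost surely on
$\{0\notin X\}$. Then $\bP^f$ has finite energy.
\end{proposition}

\begin{proof}
Fix a bounded Borel set $\Lambda$, and let $\mu_n$ be the restriction
of $\bP^f$ to $\{\#(X\cap\Lambda)=n\}$. By \eqref{campbell} and
stationarity,
\[
(n+1)\int F\,d\mu_{n+1}
=\int_\Lambda\int c_f(Y-x)\,F(Y\cup\{x\})\,\mu_n(dY)\,dx .
\]
Hence $\mu_{n+1}$ is equivalent to the image under
$(x,Y)\mapsto Y\cup\{x\}$ of the measure $dx\otimes\mu_n$, restricted
to $x\in\Lambda\setminus Y$. By induction and summation over $n$, the
law of $(X\cap\Lambda,X\setminus\Lambda)$ is equivalent to
$\pi_\Lambda\otimes\mu_0$. In particular the law of $X\setminus\Lambda$
is equivalent to $\mu_0$, and the assertion follows.
\end{proof}

We also use Stegall's variational principle, in its Hilbert space form.

\begin{theorem}\label{stegall}\cite{St}.
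Let $C$ be a nonempty closed bounded convex subset of a real Hilbert
space. Let $F:C\to\dR$ be bounded below and lower semicontinuous in
norm. Then for each $\varepsilon>0$ there is a vector $h$ with
$\|h\|<\varepsilon$ such that $F+(\cdot,h)$ attains its minimum on $C$.
\end{theorem}

\section{Shorted operators of random Toeplitz sections}\label{shorted}

Let $f\in\cK_+$ and put
\[
w=\frac f{1-f},\qquad \f_x=w^{1/2}e_x,\quad x\in G.
\]
For $Y\in\Conf$ let $P_Y$ be the orthogonal projection of $\cH$ onto
the closed span of $\{\f_x:x\in Y\}$. Define
\begin{equation}\label{sf}
s_f(Y)=\|(I-P_Y)\f_0\|^2
=\inf\Big\{\int_B|1-u|^2w:\ u\in\spn\{e_x:x\in Y\}\Big\}.
\end{equation}
If $Y$ is finite and $0\notin Y$, then by \eqref{short} this is the
Toeplitz section $[(we_x,e_y)]_{x,y\in Y\cup\{0\}}$ shorted to the
coordinate $0$. For infinite $Y$ it is the decreasing limit over the
finite subsets of $Y$. For $f\in\cK_\gamma$ we have
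$0\le s_f\le|B|/\gamma$. If $Y=\{y_1,\dots,y_m\}$, Gram's formula reads
\begin{equation}\label{gram}
\Delta(h,\f_{y_1},\dots,\f_{y_m})
=\|(I-P_Y)h\|^2\,\Delta(\f_{y_1},\dots,\f_{y_m}).
\end{equation}

\begin{lemma}\label{usc}
Let $Y_n\to Y$ in $\Conf$. Then each $u\in\ran P_Y$ is a norm limit of
vectors $u_n\in\spn\{\f_x:x\in Y_n\}$. Consequently, for each $h\in\cH$
the function $Y\mapsto\|(I-P_Y)h\|^2$ is upper semicontinuous, and
$Y\mapsto P_Yh$ is a Borel map.
\end{lemma}

\begin{proof}
Each point of $Y$ is a limit of points of $Y_n$, and $x\mapsto\f_x$ is
norm continuous. So the distance from $u$ to $\spn\{\f_x:x\in Y_n\}$
tends to $0$ when $u$ is a finite combination of the $\f_x$, $x\in Y$,
and then for all $u\in\ran P_Y$. The choice $u=P_Yh$ gives the
semicontinuity. Measurability follows by polarization, since $\cH$ is
separable.
\end{proof}

Part (2) of the next theorem has several forerunners. Conditional
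probabilities of $\bP^f$ appear as Szeg\H{o} infima in \cite{LS}, and
conditional intensities are studied through the operator
$K(I-K)^{-1}$ in \cite{GY,Yoo}. A finite-dimensional version of part
(1) is used in \cite{DKM}. We need exact equalities in infinite volume,
so we give a proof.

\begin{theorem}\label{ident}
Let $f\in\cK_+$. Then
\begin{enumerate}
\item $\bE^f(P_Xh,h)=(fh,h)$ for all $h\in\cH$;
\item $\nu^f=s_f\bP^f$, so that $c_f=s_f$ and
$\Phi(f)=\bE^fs_f^2<\infty$;
\item $s_f>0$ almost surely on $\{0\notin X\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Step 1: finite volume.} For a cube $\Lambda\subset G$ centred
at $0$, consider the nonnegative trace class operator
\[
T_\Lambda=\int_\Lambda(\cdot,\f_x)\f_x\,dx .
\]
By \eqref{planch}, $T_\Lambda$ increases strongly to $M_w$ as
$\Lambda\uparrow G$. Hence $R_\Lambda:=(I+T_\Lambda)^{-1}$ converges
strongly to $M_{1-f}$.

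Let $h_1,\dots,h_k\in\cH$. The coefficient of $z_1\cdots z_k$ in
$\det\big(I+T_\Lambda+\sum_iz_i(\cdot,h_i)h_i\big)$ can be computed
from the Fredholm series, or by factoring out $I+T_\Lambda$. Comparing
the two results gives
\begin{multline}\label{fred}
\sum_{m\ge0}\frac1{m!}\int_{\Lambda^m}
\Delta(h_1,\dots,h_k,\f_{y_1},\dots,\f_{y_m})\,dy\\
=\det(I+T_\Lambda)\,\det[(R_\Lambda h_i,h_j)]_{i,j=1}^k .
\end{multline}
By the case $k=0$, there is a probability measure $\bP_\Lambda$ on the
finite subsets of $\Lambda$ with Janossy densities
$\Delta(\f_{y_1},\dots,\f_{y_m})/\det(I+T_\Lambda)$. Put
$K^\Lambda(x,y)=(R_\Lambda\f_x,\f_y)$. Formulas \eqref{fred} and
\eqref{gram} show that $\bP_\Lambda$ is determinantal on $\Lambda$ with
kernel $K^\Lambda$. They show also that $s_f\bP_\Lambda$ has
correlation functions $\det[K^\Lambda(x_i,x_j)]_{i,j=0}^n$ with
$x_0=0$, and that
\[
\int\|(I-P_Y)h\|^2\,\bP_\Lambda(dY)=(R_\Lambda h,h).
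\]
The kernels $K^\Lambda$ converge locally uniformly to
$((1-f)\f_x,\f_y)=K_f(x,y)$. By Theorem \ref{facts},
$\bP_\Lambda\to\bP^f$ and $s_f\bP_\Lambda\to\nu^f$ weakly.

\textit{Step 2: two inequalities.} Apply the portmanteau theorem to the
bounded upper semicontinuous functions $\|(I-P_Y)h\|^2$ and
$g(Y)s_f(Y)$, where $g\ge0$ is bounded and continuous. We obtain
\begin{equation}\label{ineq}
\bE^f(P_Xh,h)\le(fh,h),\qquad \nu^f\le s_f\bP^f .
\end{equation}

\textit{Step 3: equality.} By \eqref{ineq}, $\nu^f\{s_f=0\}=0$. In view
of \eqref{campbell}, almost surely no vector $\f_x$, $x\in X$, lies in
the closed span of the others. Give the points of $X$ independent
uniform marks $U_x\in[0,1]$. For $x\in X$ let $\psi_x$ be the unit
vector in the direction of
\[
\big(I-P_{\{y\in X:\,U_y<U_x\}}\big)\f_x\ne0 .
\]
The vectors $\psi_x$ are orthonormal and lie in $\ran P_X$.

Since $\f_{x+y}=e_x\f_y$, we have $\psi_x=e_x\psi$, where $\psi$ is the
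vector that the same rule assigns to the origin in the marked
configuration $X-x$. Let $\widetilde\nu$ be the measure $\nu^f$ with
independent marks attached to all points and to the origin. For bounded
$h$, Bessel's inequality, \eqref{campbell} and \eqref{planch} give
\[
\bE^f(P_Xh,h)\ge\bE\sum_{x\in X}|(h,\psi_x)|^2
=\int\!\!\int_G|(h\overline\psi,e_x)|^2\,dx\,d\widetilde\nu
=\int_B|h|^2\widetilde f,
\]
where $\widetilde f(\xi)=\int|\psi(\xi)|^2\,d\widetilde\nu$. Comparison
with \eqref{ineq} yields $\widetilde f\le f$ almost everywhere. But
$\int_B\widetilde f=\rho=\int_Bf$. Hence $\widetilde f=f$, which proves
(1) for bounded $h$, and then for all $h$.

By (1), $\bE^fs_f=((1-f)\f_0,\f_0)=\rho$. So the two measures in the
second inequality of \eqref{ineq} have the same mass, and (2) follows.

\textit{Step 4: positivity.} If $G=\dZ^d$, the functions $e_x$ are
orthonormal, and $s_f(Y)\ge\inf w>0$ whenever $0\notin Y$.

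Let $G=\dR^d$. The event $\{P_X\ne I\}$ is translation invariant, and
it has positive probability by (1). By ergodicity it has probability
one. For such $X$ take $h\ne0$ with $P_Xh=0$. The function
$x\mapsto(h,\f_x)$ is the Fourier transform of the nonzero compactly
supported function $w^{1/2}h$. It is therefore real analytic and
nonzero for almost every $x$. For these $x$ we have
$\f_x\notin\ran P_X$, that is, $s_f(X-x)>0$. Fubini's theorem and
stationarity give (3).
\end{proof}

\section{Main results}\label{mainsec}

\subsection{Oscillating perturbations of the symbol}
We identify a positive integer $N$ with $(N,0,\dots,0)\in G$ and put
$\kappa_N=\RE e_N$. Let $f\in\cK_\gamma$ and $\delta>0$, and let
$E\subset B$ be a set of positive measure on which
$\gamma+\delta\le f\le1-\gamma-\delta$. Put
\begin{equation}\label{pert}
m_N=\frac1{|E|}\int_E\kappa_N,\qquad
\theta_N=1_E(\kappa_N-m_N),\qquad f_{t,N}=f+t\theta_N .
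\end{equation}
Then $f_{t,N}\in\cK_\gamma$ for $0<t\le\delta/2$. By the
Riemann--Lebesgue lemma, $m_N\to0$, $\theta_N\to0$ weakly, and
$\|\theta_N\|^2\to|E|/2$.

Thus the perturbation raises $\|f\|^2$ by an amount of order $t^2$. The
next theorem says that it raises $\Phi$ by less. The convexity of
$f\mapsto f/(1-f)$ contributes a positive term of order $t^2$ to $s_f$.
The points of $X$ near $\pm N$ supply trial functions which cancel this
term on average.

\begin{theorem}\label{osc}
In the above notation,
\[
\limsup_{N\to\infty}\Phi(f_{t,N})\le\Phi(f)+o(t^2)
\qquad\text{as }t\downarrow0 .
\]
\end{theorem}

\begin{proof}
The symbols $w$, $\f_x$, $P_Y$ refer to the unperturbed $f$. The
constants $C$, $C'$, and those implied by $O(\cdot)$, depend only on
$\gamma$ and $|B|$. Put
\[
b=\frac{1_E}{2f(1-f)},\qquad r_Y=(I-P_Y)\f_0,\qquad h_Y=b\,r_Y,
\]
\[
q(Y,Y')=\big((M_f-P_{Y'})h_Y,h_Y\big).
\]
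The functions $\|r_Y\|$, $\|h_Y\|$ and $|q|$ are bounded by constants
of the same kind.

\textit{Step 1: a trial function.} Fix $t$, and let $Y_N$ be
configurations such that
\[
Y_N\to Y,\qquad Y_N-N\to Y_+,\qquad Y_N+N\to Y_- .
\]
We claim that
\begin{equation}\label{trial}
\limsup_{N\to\infty}s_{f_{t,N}}(Y_N)
\le s_f(Y)+t^2\big(q(Y,Y_+)+q(Y,Y_-)\big)+Ct^3 .
\end{equation}
Let $w_{t,N}=f_{t,N}/(1-f_{t,N})$. We have
\[
\frac{1_E}{(1-f)^2}=2bw,\qquad \frac{1_E}{(1-f)^3}=4fb^2w .
\]
So Taylor's formula gives, uniformly on $B$,
\begin{equation}\label{taylor}
\frac{w_{t,N}}w
=1+2tb\kappa_N+4t^2fb^2\kappa_N^2+O(t^3)+O(|m_N|).
\end{equation}
Put $v_\pm=P_{Y_\pm}h_Y$. By Lemma \ref{usc} there are vectors
\begin{gather*}
u_N\in\spn\{\f_x:x\in Y_N\},\qquad u_N\to P_Y\f_0,\\
v_{\pm,N}\in\spn\{\f_x:x\in Y_N\mp N\},\qquad v_{\pm,N}\to v_\pm .
\end{gather*}
The vectors $e_{\pm N}v_{\pm,N}$ belong to $\spn\{\f_x:x\in Y_N\}$.
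Therefore the infimum in \eqref{sf} gives
\[
s_{f_{t,N}}(Y_N)\le\int_B
\big|\f_0-u_N-te_Nv_{+,N}-te_{-N}v_{-,N}\big|^2\,\frac{w_{t,N}}w .
\]
In the upper limit we may replace $\f_0-u_N$ by $r_Y$ and $v_{\pm,N}$
by $v_\pm$. Insert \eqref{taylor} and expand in powers of $e_N$. By the
Riemann--Lebesgue lemma only the terms free of $e_N$ survive. Each of
$\kappa_Ne_N$, $\kappa_Ne_{-N}$ and $\kappa_N^2$ has constant term
$1/2$. Hence the upper limit is at most
\[
\|r_Y\|^2+2t^2(fh_Y,h_Y)
+t^2\sum_\pm\big(\|v_\pm\|^2-2\RE(v_\pm,h_Y)\big)+Ct^3 .
\]
Since $\|v_\pm\|^2=(v_\pm,h_Y)=(P_{Y_\pm}h_Y,h_Y)$, this is
\eqref{trial}.

\textit{Step 2: the joint law of three windows.} Let $X_N$ have law
$\bP^{f_{t,N}}$. Regard the triple $(X_N-jN)_{j=-1,0,1}$ as a point
process on $G\times\{-1,0,1\}$. For a bounded window and large $N$, the
three translates of the window are disjoint. The triple is then
determinantal on the window, with kernel $K_{f_{t,N}}(x+jN,y+kN)$. By
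the Riemann--Lebesgue lemma this kernel converges locally uniformly to
\[
\begin{cases}
K_f(x,y),& j=k,\\
\frac t2K_{1_E}(x,y),& |j-k|=1,\\
0,& |j-k|=2 .
\end{cases}
\]
By Theorem \ref{facts}, the triple converges weakly to a law $\mu_t$ on
triples $(Y_-,Y,Y_+)$. All three marginals of $\mu_t$ equal $\bP^f$. By
the same theorem, $\mu_t\to\bP^f\otimes\bP^f\otimes\bP^f$ weakly as
$t\to0$.

By Skorokhod's theorem we may assume that, for fixed $t$, the triples
converge almost surely. The functions $s_{f_{t,N}}$ are nonnegative and
uniformly bounded. So Theorem \ref{ident}(2), the reverse Fatou lemma,
and the square of \eqref{trial} give
\begin{equation}\label{second}
\limsup_{N\to\infty}\Phi(f_{t,N})
\le\Phi(f)+2t^2\sum_\pm\int s_f(Y)\,q(Y,Y_\pm)\,d\mu_t+C't^3 .
\end{equation}

\textit{Step 3: cancellation.} It remains to show that the two
integrals in \eqref{second} tend to $0$ with $t$. The integrand equals
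$((M_f-P_{Y_\pm})a_Y,a_Y)$, where $a_Y=s_f(Y)^{1/2}h_Y$ is a bounded
Borel function with values in $\cH$. Approximate $a_Y$ in
$L^2(\bP^f;\cH)$ by simple functions. The resulting error is small
uniformly in $t$, because $\|M_f-P_{Y_\pm}\|\le1$ and the marginals of
$\mu_t$ do not depend on $t$. So it suffices to consider
\[
\int\alpha(Y)\beta(Y_\pm)\,d\mu_t,\qquad
\beta(Y')=((M_f-P_{Y'})h,h),
\]
where $\alpha$ is an indicator and $h\in\cH$ is fixed. Approximate
$\alpha$ and $\beta$ in $L^2(\bP^f)$ by bounded continuous functions.
Again the error is uniform in $t$. Since $\mu_t$ tends weakly to the
product measure, the integral tends to $\bE^f\alpha\cdot\bE^f\beta$.
Finally, $\bE^f\beta=0$ by Theorem \ref{ident}(1).
\end{proof}

\subsection{Symbols with two values}
Adding oscillations to reach the extreme points of a convex set, and
then applying Baire's theorem, is a familiar scheme in the theory of
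differential inclusions; see for instance \cite{DS}. Theorem \ref{osc}
controls only small amplitudes, and not uniformly in $f$. For this
reason we combine the scheme with Theorem \ref{stegall}.

\begin{theorem}\label{two}
Let $f_0\in\cK_\gamma$. There are symbols $f_n\in\cK_\gamma$, taking
only the values $\gamma$ and $1-\gamma$, such that $f_n\to f_0$ weakly
and $\Phi(f_n)\to\Phi(f_0)$.
\end{theorem}

\begin{proof}
Let $\{u_j\}_{j\ge1}$ be an orthonormal basis of the real space
$L^2(B)$, and put
\[
p(f)=\sum_{j\ge1}2^{-j}(f-f_0,u_j)^2 .
\]
The function $p$ is weakly continuous on $\cK$, and $p(f_n)\to0$
implies that $f_n\to f_0$ weakly. Fix $\varepsilon>0$. By Lemma
\ref{lsc} and Theorems \ref{ident} and \ref{stegall}, there is $h$ with
$\|h\|<\varepsilon$ such that
\[
F(f)=\Phi(f)+\varepsilon^{-1}p(f)-\varepsilon\|f\|^2+(f,h)
\]
attains its minimum on $\cK_\gamma$ at some $f=f_\varepsilon$.

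Suppose that $\gamma<f_\varepsilon<1-\gamma$ on a set of positive
measure. Then we can choose $\delta$ and $E$, and perturb
$f_\varepsilon$ as in \eqref{pert}. Since $\theta_N\to0$ weakly and
$\|\theta_N\|^2\to|E|/2$, Theorem \ref{osc} gives
\[
\limsup_{N\to\infty}F(f_\varepsilon+t\theta_N)
\le F(f_\varepsilon)-\tfrac12\varepsilon|E|t^2+o(t^2).
\]
For small $t$ this contradicts minimality. Hence $f_\varepsilon$ takes
only the values $\gamma$ and $1-\gamma$, up to a null set.

The inequality $F(f_\varepsilon)\le F(f_0)$ yields
\[
\Phi(f_\varepsilon)+\varepsilon^{-1}p(f_\varepsilon)
\le\Phi(f_0)+\varepsilon\big(|B|+2|B|^{1/2}\big).
\]
As $\varepsilon\to0$ we get $p(f_\varepsilon)\to0$ and
$\limsup\Phi(f_\varepsilon)\le\Phi(f_0)$. The inequality
$\liminf\Phi(f_\varepsilon)\ge\Phi(f_0)$ follows from Lemma \ref{lsc}.
\end{proof}

\subsection{Projection processes with finite energy}

\begin{theorem}\label{main}
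Let $G=\dZ^d$ or $G=\dR^d$, $d\ge1$, and let $0<\rho<|B|$.
\begin{enumerate}
\item For each $f\in\cK_+$ there are Borel sets $A_n\subset B$ with
$|A_n|=\rho$ such that
\[
1_{A_n}\to f\ \text{ weakly},\qquad \Phi(1_{A_n})\to\Phi(f),
\]
and every process $\bP^{1_{A_n}}$ has finite energy.
\item For each Borel set $A_0\subset B$ with $|A_0|=\rho$ and each
$\varepsilon>0$, there is a Borel set $A\subset B$ with $|A|=\rho$ and
$|A\triangle A_0|<\varepsilon$ such that $\bP^{1_A}$ has finite energy.
\end{enumerate}
In particular, there are stationary projection processes on $G$ that
are not number rigid.
\end{theorem}

\begin{proof}
Give the set $\{f\in\cK:\Phi(f)<\infty\}$ the topology in which
$f_n\to f$ means that $f_n\to f$ weakly and $\Phi(f_n)\to\Phi(f)$. This
space is homeomorphic to the graph
\[
\{(f,r):\Phi(f)\le r\}\cap\bigcap_{k\ge1}\{(f,r):\Phi(f)>r-1/k\}
\subset\cK\times\dR .
\]
By Lemma \ref{lsc} the graph is a $G_\delta$ set, so the space is
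Polish. Let $\cX$ be the closure of $\cK_+$ in it. Then $\cX$ is Polish
too. Put $\rho_0=\bP^f(0\in X)$; this number equals $\rho$ if $G=\dZ^d$
and $0$ if $G=\dR^d$. For $k\ge1$ define
\begin{align*}
U_k&=\Big\{f\in\cX:\ \int_Bf(1-f)<1/k\Big\},\\
V_k&=\big\{f\in\cX:\ \bP^f(c_f=0)<\rho_0+1/k\big\}.
\end{align*}
We show that all these sets are open and dense in $\cX$.

The function $\int_Bf(1-f)=\rho-\|f\|^2$ is weakly upper
semicontinuous, so $U_k$ is open. Any $f_0\in\cK_+$ belongs to
$\cK_\gamma$ for some $\gamma<1/(k|B|)$. The symbols given by Theorem
\ref{two} then lie in $U_k$ and converge to $f_0$ in $\cX$. Hence $U_k$
is dense.

The set $V_k$ contains $\cK_+$ by Theorem \ref{ident}, so it is dense.
To see that it is open, let $f_n\to f$ in $\cX$. For each real bounded
continuous $g$,
\[
\bE^{f_n}(c_{f_n}-g)^2
=\Phi(f_n)-2\int g\,d\nu^{f_n}+\int g^2\,d\bP^{f_n}
\longrightarrow\bE^f(c_f-g)^2 .
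\]
If $\chi$ is a bounded $1$-Lipschitz function on $\dR$, then
$\bE^{f_n}\chi(g)\to\bE^f\chi(g)$, and therefore
\[
\limsup_{n\to\infty}\big|\bE^{f_n}\chi(c_{f_n})-\bE^f\chi(c_f)\big|
\le2\,\|c_f-g\|_{L^2(\bP^f)} .
\]
The right side can be made arbitrarily small. So the law of $c_{f_n}$
under $\bP^{f_n}$ converges weakly to the law of $c_f$ under $\bP^f$.
Since $\{0\}$ is closed,
\[
\limsup_{n\to\infty}\bP^{f_n}(c_{f_n}=0)\le\bP^f(c_f=0).
\]
Thus $V_k$ is open.

By Baire's theorem, $\bigcap_k(U_k\cap V_k)$ is dense in $\cX$. Each
element $f$ of this set is an indicator and satisfies
$\bP^f(c_f=0)\le\bP^f(0\in X)$. As $c_f$ vanishes on $\{0\in X\}$, it
follows that $c_f>0$ almost surely on $\{0\notin X\}$. By Proposition
\ref{energy}, $\bP^f$ has finite energy. This proves (1).

Since $\cK_+$ is dense in $\cK$, part (1) shows that the indicators of
sets with finite energy are weakly dense in $\cK$. For $|A|=|A_0|=\rho$
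we have $|A\triangle A_0|=2\rho-2(1_A,1_{A_0})$, and (2) follows.
\end{proof}

\subsection{Prediction and completeness}
A projection process can be almost as unpredictable from its exterior
as an independent process.

\begin{corollary}\label{near}
Let $\varepsilon>0$.
\begin{enumerate}
\item If $G=\dZ^d$ and $0<\rho<1$, there is a set $A\subset\dT^d$ with
$|A|=\rho$ such that $\bP^{1_A}$ has finite energy and
\[
\bE^{1_A}\Big(\bP^{1_A}\big(0\in X\bigm|X\setminus\{0\}\big)-\rho\Big)^2
<\varepsilon .
\]
\item If $G=\dR^d$ and $\rho>0$, there is a bounded set
$A\subset\dR^d$ with $|A|=\rho$ such that $\bP^{1_A}$ has finite energy
and $\bE^{1_A}(c_{1_A}-\rho)^2<\varepsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the constant symbol $f=\rho/|B|$ we have
$s_f\le\|\f_0\|^2=\rho/(1-\rho/|B|)$ and $\bE^fs_f=\rho$. Hence
$\Phi(f)\le\rho^2/(1-\rho/|B|)$. By Theorem \ref{main} there is a set
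$A$ with finite energy such that
\[
\Phi(1_A)<\frac{\rho^2}{1-\rho/|B|}+\frac\varepsilon2 .
\]
In case (2) the variance of $c_{1_A}$ equals $\Phi(1_A)-\rho^2$, and it
suffices to take $B$ large.

In case (1) we have $|B|=1$. Let $p$ be the conditional probability in
the statement. Then $c_{1_A}=p/(1-p)$ on $\{0\notin X\}$, so
$\Phi(1_A)=\bE^{1_A}[p^2/(1-p)]$. The function $p^2/(1-p)$ has second
derivative at least $2$ on $[0,1)$, and $\bE^{1_A}p=\rho$. Therefore
\[
\bE^{1_A}(p-\rho)^2\le\Phi(1_A)-\frac{\rho^2}{1-\rho}<\varepsilon .
\qedhere
\]
\end{proof}

For every projection process $\bP^{1_A}$, the system $\{e_x:x\in X\}$
is almost surely complete in $L^2(A)$. This is due to Lyons \cite{Ly}
for $\dZ^d$ and to Bufetov, Qiu and Shamov \cite{BQS} for $\dR^d$. For
the sine process on $\dR$, completeness is lost when two points are
removed \cite{B19}. For our sets the excess is infinite.

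\begin{corollary}\label{excess}
Let $\bP^{1_A}$ have finite energy. Then almost surely, for every
bounded set $\Lambda$, the system $\{e_x:x\in X\setminus\Lambda\}$ is
complete in $L^2(A)$.
\end{corollary}

\begin{proof}
It is enough to treat a sequence of cubes $\Lambda$ exhausting $G$. By
finite energy, $\bP^{1_A}(X\cap\Lambda=\emptyset\mid X\setminus\Lambda)>0$
almost surely. So the law of $X\setminus\Lambda$ is absolutely
continuous with respect to $\bP^{1_A}$, and the completeness theorem
just quoted applies to it.
\end{proof}

\begin{remark}
Let $d=1$, and give the sets of measure $\rho$ the metric
$|A\triangle A'|$. By Theorems \ref{Ghth} and \ref{main}, the sets with
a rigid process and the sets with a finite energy process are both
dense. The first class is residual. Indeed, for an interval $\Lambda$
the quantity
\[
\inf_g\ \bE^{1_A}\min\big\{1,\,|\#(X\cap\Lambda)-g(X\setminus\Lambda)|\big\},
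\]
with $g$ bounded and continuous, is upper semicontinuous in $A$.
Rigidity means that it vanishes for a sequence of intervals exhausting
$G$, which is a $G_\delta$ condition. The category argument for Theorem
\ref{main} takes place in a different space, whose topology records the
value of $\Phi$.
\end{remark}

\begin{remark}
Our proof gives no control on the boundary of $A$. For $d=1$ some
irregularity is unavoidable, by the results of \cite{BDQ}. For $d\ge2$
we do not decide whether regular sets, such as a ball or a cube, give
processes with finite energy.
\end{remark}

\end{document}
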